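\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\rb}{\bar\rho}
\newcommand{\nr}{\mathrm{nr}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{CG}{Theorem of Calegari and Geraghty}

\title[Generators of ideal class groups]{Generators of ideal class groups of dihedral and cyclotomic number fields}
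\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11R29; Secondary 11R18, 11F80}

\begin{document}

\begin{abstract}
Class number formulas give the order of a class group, but say little about the number of generators it needs as a Galois module. For a dihedral field attached to a quadratic order of discriminant $D$, Minkowski's bound allows as many as $|D|^{1/2}$. We prove that, away from the primes dividing $6D$, there are always $40\log|D|$ classes whose conjugates generate the minus class group of a dihedral CM-field, or the whole class group if the order is imaginary. This is best possible up to a factor $\log\log|D|$. The proof compares a class field tower with a Hecke algebra of weight one. We also show that class groups of real cyclotomic fields need very many generators as abelian groups; in particular, the plus class number exceeds every power of the conductor for almost all conductors.
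\end{abstract}

\maketitle

\section{Notation}

Throughout, $\ell$ is a prime and $K$ a number field. We write
\begin{itemize}
\item $\OO_K$, $E_K$, $\Cl(K)$ and $h(K)$ for the ring of integers, the unit group, the class group and the class number;
\item $K^1$ for the Hilbert class field and $G_K$ for the absolute Galois group;
\item $\sigma$ for a complex conjugation;
\item $K^+$ for the maximal real subfield of a CM-field $K$, and $\Cl^-(K)$ for the kernel of the norm $\Cl(K)\to\Cl(K^+)$;
\item $\rk_\ell C=\dim C/\ell C$ for the $\ell$-rank of an abelian group $C$;
\item $\nu(n)$ for the number of primes dividing $n$.
\end{itemize}
If $V$ is a finite dimensional representation of $G_\Q$ in characteristic $\ell$, then
\begin{itemize}
\item $\ad V=\operatorname{End}(V)$, with the action by conjugation;
\item $H^1_\nr(V)$ is the space of classes in $H^1(G_\Q,V)$ whose restriction to the inertia group $I_p$ vanishes for every prime $p$.
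\end{itemize}

Two standard facts will be used. First, suppose that $\ell$ is odd and that $G_\Q$ acts on $V$ through a finite group $\Delta=\Gal(M/\Q)$ of order prime to $\ell$. Restriction to $G_M$ and class field theory then give
\begin{equation}\label{E1}
H^1_\nr(V)\simeq\Hom_\Delta(\Cl(M),V).
\end{equation}
Second, for any finite group $G$, a finite $\Z[G]$-module $C$ can be generated by
\begin{equation}\label{E2}
\max_V\ \dim\Hom_G(C,V)
\end{equation}
elements, where $V$ runs through the irreducible representations of $G$ over the fields $\overline\F_\ell$ with $\ell\mid\#C$. Indeed, by Nakayama's lemma we may assume that $C$ is semisimple. Then \eqref{E2} is the largest multiplicity of a simple summand, and a sum of pairwise non-isomorphic simple modules is cyclic.

\section{The inequality of Golod and Shafarevich}

Golod and Shafarevich \cite{GS} showed that the Galois group of an $\ell$-class field tower is infinite when it has few relations compared with its generators. We apply their counting argument to a commutative ring attached to the tower. Such a ring may be finite, but we shall see that it has to be exponentially large. The rings in question were studied by Boston \cite{Bo} and by Allen and Calegari \cite{AC} in connection with the Fontaine--Mazur conjecture.

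Let $\ell\ge5$, and let $\OO$ be the ring of integers of a finite extension $\cK$ of $\Q_\ell$, with uniformizer $\varpi$ and residue field $\F$. We call $\rb:G_\Q\to\GL_2(\F)$ \emph{admissible} if it is absolutely irreducible, odd (that is, $\det\rb(\sigma)=-1$), unramified at $\ell$, and has an image of order prime to $\ell$.

Given such a $\rb$, let $M$ be the fixed field of its kernel and $M^\infty$ the maximal unramified pro-$\ell$ extension of $M$. Put
$$\Delta=\Gal(M/\Q),\qquad P=\Gal(M^\infty/M),\qquad\Pi=\Gal(M^\infty/\Q).$$
The group $\Pi$ is topologically finitely generated. Hence $\rb$, regarded as a representation of $\Pi$, has a universal deformation ring $R$ over $\OO$; see \cite{M2}.

\begin{prop}\label{P1}
Let $\rb$ be admissible, and put $r=\dim H^1_\nr(\ad\rb)$. Then
\begin{enumerate}
\item[a)] $\dim H^1(\Pi,\ad\rb)=r$ and $\dim H^2(\Pi,\ad\rb)\le r+1$;
\item[b)] $\dim_\F R/\varpi R\ge\frac34\left(\frac32\right)^r$.
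\end{enumerate}
\end{prop}

The commutative form of the counting argument is well known. We include its short proof.

\begin{lem}\label{L1}
Let $B=\F[[x_1,\dots,x_r]]/(g_1,\dots,g_m)$, where each $g_i$ lies in the square of the maximal ideal. Then $\dim_\F B\ge(1-z^2)^m(1-z)^{-r}$ for all real $z$ with $0<z<1$.
\end{lem}

\begin{proof}
For a quotient $S$ of the power series ring, with maximal ideal $\fm$, put $a_j(S)=\dim S/\fm^{j+1}$ for $j\ge0$ and $a_j(S)=0$ for $j<0$. The series
$$H_S(z)=(1-z)\sum_{j\ge0}a_j(S)z^j=\sum_{j\ge0}\dim(\fm^j/\fm^{j+1})\,z^j$$
converges for $0<z<1$, and it is at most $\dim S$. If $g\in\fm^2$ and $j\ge1$, the sequence
$$S/\fm^{j-1}\xrightarrow{\ g\ }S/\fm^{j+1}\longrightarrow S/(g,\fm^{j+1})\longrightarrow0$$
is exact. Thus $a_j(S/gS)\ge a_j(S)-a_{j-2}(S)$ for all $j$, and so $H_{S/gS}(z)\ge(1-z^2)H_S(z)$. Start from the power series ring, whose series is $(1-z)^{-r}$, and apply this $m$ times.
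\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
a) Since $\ell\nmid\#\Delta$, we have
$$H^i(\Pi,\ad\rb)=\bigl(H^i(P,\Z/\ell)\otimes\ad\rb\bigr)^\Delta.$$
For $i=1$ this is $\Hom_\Delta(\Cl(M),\ad\rb)$, which has dimension $r$ by \eqref{E1}.

For $i=2$ we follow Shafarevich's bound for the relation rank and keep track of the action of $\Delta$. Put $Y=\Spec\OO_M$. As $M^\infty$ has no unramified cyclic extension of degree $\ell$, the Hochschild--Serre spectral sequence embeds $H^2(P,\Z/\ell)$ into the \'etale cohomology group $H^2(Y,\Z/\ell)$. The field $M$ is totally complex, and by Artin--Verdier duality \cite{M1} the latter group is dual to $S=\Ext^1_Y(\Z/\ell,\mathbb G_m)$. There is an exact sequence
$$0\longrightarrow E_M/E_M^\ell\longrightarrow S\longrightarrow\Cl(M)[\ell]\longrightarrow0.$$
All these maps are natural, hence compatible with $\Delta$. Therefore
$$\dim H^2(\Pi,\ad\rb)\le\dim\Hom_\Delta(E_M/E_M^\ell,\ad\rb)+\dim\Hom_\Delta(\Cl(M)[\ell],\ad\rb).$$
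The $\Delta$-modules $\Cl(M)[\ell]$ and $\Cl(M)/\ell$ have the same composition factors and are semisimple, so the second term equals $r$. Next, $\zeta_\ell\notin M$ because $M$ is unramified at $\ell$. The unit theorem of Dirichlet and Herbrand thus gives $E_M/E_M^\ell\oplus\F_\ell\simeq\F_\ell[\Delta/\langle\sigma\rangle]$. By Frobenius reciprocity the first term is
$$\dim(\ad\rb)^\sigma-\dim(\ad\rb)^\Delta=2-1=1.$$

b) By Mazur's obstruction theory \cite[\S1.6]{M2}, the ring $R/\varpi R$ is a quotient of a power series ring over $\F$ in $\dim H^1(\Pi,\ad\rb)$ variables. The kernel lies in the square of the maximal ideal and is generated by at most $\dim H^2(\Pi,\ad\rb)$ elements. Now apply Lemma \ref{L1} with $m=r+1$ and $z=\frac12$.
\end{proof}

\section{The theorem of Calegari and Geraghty}

An upper bound for $R$ comes from modular forms. A comparison between a Selmer rank and a Hecke algebra of weight two already underlies Dummigan's approach \cite{Du} to Watkins' conjecture. We work in weight one, where the spaces of forms have a size independent of $\ell$. The following is \cite[Theorem 1.4]{CG}.

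\begin{CG}
Let $\ell\ge3$, and let $\rb:G_\Q\to\GL_2(\F)$ be odd, irreducible, unramified at $\ell$, and of conductor $N$. Let $R^{\min}$ be the universal ring for its minimal deformations unramified at $\ell$. There are a quotient $X$ of $X_1(N)$ over $\OO$ and a vector bundle $\cL$ on $X$ with the following property. If $\mathbb T$ is the Hecke algebra of $H^1(X,\omega\otimes\cL)$ and $\fm$ is the maximal ideal belonging to $\rb$, then $R^{\min}\simeq\mathbb T_\fm$, and $H^1(X,\omega\otimes\cL)_\fm$ is free over $\mathbb T_\fm$.
\end{CG}

Here $\omega$ is the line bundle of modular forms of weight one. For $\ell\ge5$, the automorphism groups of elliptic curves have order prime to $\ell$, and modular curves with such automorphisms may be read as stacks. We take $\F$ large enough, and $\rb$ of minimal conductor among its twists. From the definitions in \cite[Sect.~3]{CG} we need two things.
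\begin{enumerate}
\item A deformation $\rho$ is minimal if $\det\rho$ is the Teichm\"uller lift of $\det\rb$ and $\rho(I_p)\to\rb(I_p)$ is bijective for all $p$, these inertia images having order prime to $\ell$.
\item $\cL=(\pi_*\OO_{X'}\otimes_\OO W)^H$, where $X'$ is a quotient of the modular curve $X(N)$ of full level $N$, the map $\pi:X'\to X$ is a Galois covering whose group $H$ is a subquotient of $\GL_2(\Z/N)$, and $W$ is a lattice in an irreducible representation of $H$.
\end{enumerate}
When there are no vexing primes in the sense of \cite{CG}, the bundle $\cL$ is trivial of rank one.

\begin{thm}\label{T1}
If $\rb$ is admissible and has conductor $N$, then
$$\dim H^1_\nr(\ad\rb)\le15\log N+3.$$
\end{thm}

\begin{proof}
Enlarging $\F$ and twisting $\rb$ to minimal conductor change neither the hypotheses nor the left hand side. We have $N\ge3$ since $\det\rb$ is odd.

Let $\rho$ be a deformation of $\rb$ that factors through $\Pi$. As $M^\infty/M$ is unramified, $\rho(I_p)\to\rb(I_p)$ is bijective for all $p$; in particular $\rho$ is unramified at $\ell$. The quotient of $\det\rho$ by the Teichm\"uller lift of $\det\rb$ is an everywhere unramified pro-$\ell$ character of $G_\Q$, hence trivial. So $\rho$ is minimal. We obtain a map $R^{\min}\to R$, which is onto because it is injective on tangent spaces.

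Put $\cE=\omega\otimes\cL$. The module $H^1(X,\cE)_\fm$ is a direct summand of $H^1(X,\cE)$, and it is non-zero and free over $R^{\min}$. Hence
$$\dim R/\varpi R\le\dim H^1(X,\cE)/\varpi H^1(X,\cE).$$
The $\OO$-rank of $H^1(X,\cE)$ is $\dim H^1(X_\cK,\cE)$, and its $\varpi$-torsion is a quotient of $H^0(X_\F,\cE)$. Therefore
\begin{equation}\label{E3}
\dim R/\varpi R\le\dim H^0(X_\F,\cE)+\dim H^1(X_\cK,\cE).
\end{equation}

Now $\cE$ is the sheaf of $H$-invariants in $\cE'=\pi_*\omega\otimes W$. The quotient $\cE'/\cE$ has no $\varpi$-torsion, so $\cE$ injects into $\cE'$ on the special fibre. On the generic fibre it is a direct summand. It follows that the right hand side of \eqref{E3} is at most
$$\operatorname{rank}W\cdot\bigl(\dim H^0(X(N)_\F,\omega)+\dim H^1(X(N)_\cK,\omega)\bigr).$$
We have $\operatorname{rank}W\le(\#H)^{1/2}\le N^2$. On $X(N)$, the bundle $\omega$ has total degree $\#\GL_2(\Z/N)/24$, spread evenly over $\varphi(N)$ geometric components. Thus it has at most $N^4/24+N\le N^4$ independent sections, over $\F$ as well as over $\cK$. By Serre duality, $H^1(X(N)_\cK,\omega)$ is dual to the space of cusp forms of weight one, so its dimension is also at most $N^4$.

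Together with Proposition \ref{P1}.b) this gives $\frac34(\frac32)^r\le2N^6$ for $r=\dim H^1_\nr(\ad\rb)$. Taking logarithms proves the theorem.
\end{proof}

\section{Minkowski's bound for dihedral fields}

Lemmermeyer \cite{L} used class field theory to carry results on the order of $\Cl^-(K)$ from cyclotomic fields over to CM-fields. The simplest normal CM-fields that are not abelian are the dihedral ones, whose class number one problem was studied in \cite{LOO}. We now turn from the order of their class groups to the structure.

Let $k$ be a quadratic field of discriminant $d$, and let $\tau$ be its non-trivial automorphism. Let $\OO_f$ be the order of conductor $f$, and put $D=df^2$. We consider a field $L$ between $k$ and the ring class field of $\OO_f$ in the narrow sense, and write
$$A=\Gal(L/k),\qquad G=\Gal(L/\Q).$$
The field $L$ is unramified outside $D$. The Artin map of $L/k$ kills the id\`eles of $\Q$, so each element of $G\setminus A$ is an involution and acts on $A$ by inversion. Every dihedral field arises in this way, with $A$ cyclic. If $k$ is real and $L$ is not, then $\sigma\in A$ is central and $L$ is a CM-field.

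Minkowski's bound gives $\log h(L)\ll(L:\Q)\log|D|$, and this limits the number of generators of $\Cl(L)$. If $\ell\equiv1\bmod\#A$, the simple $\F_\ell[G]$-modules have dimension at most $2$, so a count of orders gains almost nothing from the Galois action. The degree of $L$ can be $|D|^{1/2+o(1)}$, and we know of no earlier bound that is essentially better. Our main result is

\begin{thm}\label{T2}
Assume that $L$ is not totally real, and put
$$C=\begin{cases}\Cl(L)\otimes\Z[1/6D]&\text{if $k$ is imaginary,}\\ \Cl^-(L)\otimes\Z[1/6D]&\text{if $k$ is real.}\end{cases}$$
Let $t$ be the largest $\ell$-rank of $A$ for primes $\ell\nmid6D$. Then $C$ is generated as a $\Z[G]$-module by at most
$$40\log|D|+\binom t2$$
elements. In particular, $40\log|D|$ elements suffice if $L/k$ is cyclic, and $O(\log^2|D|)$ elements suffice in all cases.
\end{thm}

To apply Theorem \ref{T1} we need a case of Tate's lifting theorem for projective representations (see \cite{Se}), with a bound for the conductor.

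\begin{lem}\label{L2}
Let $\eta:A\to\overline\F_\ell^{\,\times}$ be a character. There is a ray class character $\psi$ of $k$ with values in $\overline\F_\ell^{\,\times}$ such that $\psi/\psi^\tau=\eta$ and the finite part of its conductor divides $f\sqrt d$.
\end{lem}

\begin{proof}
Let $J$ be the id\`ele group of $k$. Let $U$ be the subgroup of id\`eles that are positive at the real places, and units congruent to $1\bmod f\sqrt d$ at the finite places. We claim that
$$x\in J,\quad x^{1-\tau}\in k^\times U\quad\Longrightarrow\quad\eta(x)=1.$$

Write $x^{1-\tau}=\alpha u$ with $\alpha\in k^\times$ and $u\in U$. Taking norms shows that $N\alpha$ is a positive rational number and a unit at every prime, so $N\alpha=1$. By Hilbert 90, $\alpha=\beta^{1-\tau}$ with $\beta\in k^\times$. After replacing $x$ by $x/\beta$ we have $x^{1-\tau}=u$.

Multiplying $x$ by an id\`ele of $\Q$ changes neither $u$ nor $\eta(x)$. We may therefore assume that $x$ is positive at the real places, and that each component $x_p$ lies in $\OO_k\otimes\Z_p$ and is not divisible by $p$. Write $x_p=a+b(d+\sqrt d)/2$ with $a,b\in\Z_p$. Then
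$$b\sqrt d=x_p-x_p^\tau=x_p^\tau(u_p-1),$$
so $b$ is divisible by $fx_p^\tau$ in $\OO_k\otimes\Z_p$. In particular $x_p\in\OO_f\otimes\Z_p$. If $x_p$ were not a unit, $p$ would divide $b$. Then $p\nmid a$, and $x_p$ would be a unit after all. Thus $x_p\in(\OO_f\otimes\Z_p)^\times$ for all $p$, and $\eta(x)=1$ as claimed.

Consequently $x^{1-\tau}\mapsto\eta(x)$ defines a character on a subgroup of the finite group $J/k^\times U$. Since $\overline\F_\ell^{\,\times}$ is divisible, it extends to a character $\psi$ of the whole group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Fix a prime $\ell\nmid6D$ and an irreducible representation $V$ of $G$ over $\overline\F_\ell$. By \eqref{E2} it is enough to bound $\dim\Hom_G(C,V)$. If $k$ is real, then $\sigma$ acts as $-1$ on $C$, so we may assume that it acts as $-1$ on $V$. In either case $\Hom_G(C,V)=\Hom_G(\Cl(L),V)$.

\medskip\noindent
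(i) We first show that
\begin{equation}\label{E4}
\dim H^1_\nr(V)\le30\log|D|+3.
\end{equation}
There are two cases.
\begin{enumerate}
\item[1.] $V$ is a character of order at most $2$. If $V$ is trivial, then $H^1_\nr(V)=0$. Otherwise $V$ belongs to a quadratic field $k'$ unramified outside $D$, whose discriminant has absolute value at most $8|D|$. Hence $h(k')\le8|D|$, and \eqref{E4} follows from \eqref{E1}.

\item[2.] $V=\Ind_A^G\eta$ with $\eta^2\ne1$. Choose $\psi$ as in Lemma \ref{L2}, and put $\rb=\Ind_{G_k}^{G_\Q}\psi$. This representation is absolutely irreducible because $\psi\ne\psi^\tau$, and its image has order prime to $\ell$. Its conductor divides $|d|\cdot|N(f\sqrt d\,)|=d^2f^2$. So it is unramified at $\ell$, and its conductor is at most $D^2$.

If $k$ is imaginary, then $\sigma\notin G_k$, so $\rb(\sigma)$ has trace $0$ and $\rb$ is odd. If $k$ is real, then
$$\det\rb(\sigma)=\psi(\sigma)\psi^\tau(\sigma)=\eta(\sigma)=-1.$$
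Thus $\rb$ is admissible. Writing $\chi$ for the quadratic character of $k$, we have
$$\ad\rb\simeq1\oplus\chi\oplus\Ind(\psi/\psi^\tau)=1\oplus\chi\oplus V,$$
and Theorem \ref{T1} gives \eqref{E4}.
\end{enumerate}

\noindent
(ii) Put $\Gamma=\Gal(L^1/\Q)$. A class in $H^1(\Gamma,V)\subseteq H^1(G_\Q,V)$ is unramified outside $D$. For $p\mid D$ we have $p\ne\ell$, so $I_p$ is an extension of $\Z_\ell$ by a group of order prime to $\ell$. Hence $\dim H^1(I_p,V)\le\dim V\le2$, and
\begin{equation}\label{E5}
\dim H^1(\Gamma,V)\le\dim H^1_\nr(V)+2\nu(D)\le33\log|D|+3.
\end{equation}

\noindent
(iii) The inflation--restriction sequence for $\Gal(L^1/L)\simeq\Cl(L)$ contains
$$H^1(\Gamma,V)\longrightarrow\Hom_G(\Cl(L),V)\longrightarrow H^2(G,V).$$
Let $A_\ell$ be the $\ell$-Sylow subgroup of $A$. It is normal of index prime to $\ell$ in $G$, and acts trivially on $V$. Therefore $H^2(G,V)=(H^2(A_\ell,\F_\ell)\otimes V)^{G}$.

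The module $H^2(A_\ell,\F_\ell)$ is an extension of $\Hom(\Lambda^2A_\ell,\F_\ell)$ by $\Ext(A_\ell,\F_\ell)$. The group $G$ acts trivially on the first of these and through $\chi$ on the second. As $V$ is irreducible,
$$\dim H^2(G,V)\le\max\Bigl\{\binom t2,\,t\Bigr\}\le\binom t2+1.$$
Combining this with \eqref{E5} and $|D|\ge3$, we find
$$\dim\Hom_G(C,V)\le33\log|D|+4+\binom t2\le40\log|D|+\binom t2.$$
The last assertion holds because $t\le\log\#A\ll\log|D|$.
\end{proof}

Harbater \cite{Ha} conjectured that the Galois group of a finite tame extension of $\Q$, unramified outside a squarefree integer $n$, can be generated by $\log n+O(1)$ elements. Our argument gives this order of magnitude in the second step of the class field tower, apart from the primes that we have inverted.

\begin{cor}\label{C1}
Let $k$ be an imaginary quadratic field of discriminant $d$, and let $F$ be the maximal unramified abelian extension of $k^1$ whose degree over $k^1$ is prime to $6d$. Then $\Gal(F/\Q)$ is generated by $O(\log|d|)$ elements, with an absolute implied constant.
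\end{cor}

\begin{proof}
Take $L=k^1$, so that $D=d$ and $C\simeq\Gal(F/L)$. The group $G$ has $O(\log|d|)$ generators. Lift them to $\Gal(F/\Q)$, and let $C_0$ be the intersection of $C$ with the subgroup generated by the lifts. Then $C_0$ is normal, and $\Gal(F/\Q)/C_0$ is the semidirect product of $C/C_0$ and $G$.

Hence every $G$-homomorphism $C/C_0\to V$ is the restriction of a class in $H^1(\Gamma,V)$. By \eqref{E2} and \eqref{E5}, the module $C/C_0$ has $O(\log|d|)$ generators. Representatives of these, together with the lifts, generate $\Gal(F/\Q)$.
\end{proof}

\noindent{\bf Example.}
The bound for cyclic $L/k$ is sharp up to a factor $\log\log|D|$. Let $k=\Q(i)$, and let $f=q_1\cdots q_s$ be the product of the first $s$ primes congruent to $-1\bmod20$. The ring class field modulo $q_j$ is cyclic of degree $(q_j+1)/2$ over $k$ and totally ramified at $q_j$. Let $F$ be the compositum of the quintic subextensions. Then $\Gal(F/k)\simeq(\Z/5)^s$, and the factors are the inertia groups.

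Let $L$ be the fixed field of the elements with coordinate sum $0$. Then $F/L$ is unramified, and $G$ acts on $\Gal(F/L)\simeq(\Z/5)^{s-1}$ by the scalars $\pm1$. So $C$ needs at least $s-1$ generators, whereas $\log|D|\ll s\log s$.

\medskip\noindent{\bf Remark.}
Theorem \ref{T2} does not cover the primes dividing $6D$, nor totally real $L$. We have also not been able to prove its analogue for cyclotomic fields. There $k$ has to be replaced by $\Q\times\Q$, the representation $\rb$ becomes reducible, and the theorem of Calegari and Geraghty no longer applies.

\section{Cornell's bound for real cyclotomic fields}

For cyclotomic fields we prove results in the opposite direction, now counting generators of the class group as an abelian group. Let $h_n^+$ be the class number of $\Q(\zeta_n)^+$, fix any prime $\ell$, and put $r(n)=\rk_\ell\Cl(\Q(\zeta_n)^+)$.

Cornell and Rosen \cite{CR} bounded $r(n)$ from below in terms of the number of prime factors $p\equiv1\bmod\ell$ of $n$, and Cornell \cite{Co} showed that the growth is exponential in this number. Shparlinski \cite{Sh} studied class field towers of $\Q(\zeta_n)$ for typical $n$. The arguments of \cite{CR} and \cite{Co} take place in subfields of $\ell$-power degree. We apply the same genus theory over the full decomposition field of two ramified primes, whose degree is usually much larger.

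\begin{thm}\label{T3}
Let $\ell$ be a prime.
\begin{enumerate}
\item[(i)] For every $\eps>0$, the integers $n$ with $r(n)\ge(\log n)^{(1-\eps)\log\log\log n}$ have density $1$.
\item[(ii)] There is a constant $c$ such that $r(n)\ge n(\log n)^{-c\log\log\log n}$ for infinitely many $n$.
\item[(iii)] Both $\sum_{n\le x}r(n)$ and $\sum_{n\le x}\log h_n^+$ are $x^{2+o(1)}$ as $x\to\infty$.
\end{enumerate}
\end{thm}

The algebraic part of the proof is

\begin{prop}\label{P2}
Let $p$ and $q$ be distinct prime factors of $n$, both congruent to $1\bmod2\ell$. Let $n'$ be the largest divisor of $n$ prime to $pq$, and let $g$ be the index of $\langle-1,p,q\rangle$ in $(\Z/n')^\times$. Then $r(n)\ge g-\nu(n)-2$.
\end{prop}

\begin{proof}
Let $Z\subseteq\Q(\zeta_{n'})$ be the fixed field of $\langle-1,p,q\rangle$. It is real of degree $g$, and $p$ and $q$ split completely in it. Let $F$ be a real cyclic field of degree $\ell$ and conductor $pq$, and put $L=ZF$. Then $L/Z$ is cyclic of degree $\ell$, with $2g$ ramified prime ideals and no ramified infinite place.

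We use Chevalley's count of ambiguous ideals. The invariant ideals of $L$ modulo the ideals of $Z$ form a group $(\Z/\ell)^{2g}$. The invariant principal ideals modulo the principal ideals of $Z$ form the group $H^1(L/Z,E_L)$. By the Herbrand quotient, its order is $\ell\,(E_Z:N_{L/Z}E_L)\le\ell^{g+1}$. So the group of classes of invariant ideals has a quotient $(\Z/\ell)^{g-1}$, and $\rk_\ell\Cl(L)\ge g-1$.

The field $K=\Q(\zeta_n)^+$ contains $L$, and the norm $\Cl(K)\to\Cl(L)$ has cokernel $\Gal(K\cap L^1/L)$. This is a subquotient of $(\Z/n)^\times$, so its $\ell$-rank is at most $\nu(n)+1$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
(i) Almost all $n\le x$ have two prime factors $p,q\equiv1\bmod2\ell$; choose such a pair. Put $y=\log\log x$, and let $s$ run through the odd primes up to $y$. If $\nu_s(n)$ is the number of prime factors of $n$ congruent to $1\bmod s$, then $(\Z/n')^\times/\langle-1,p,q\rangle$ has $s$-rank at least $\nu_s(n)-4$. Hence
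$$\log g\ge u(n)-O(y),\qquad\text{where }u(n)=\sum_s\nu_s(n)\log s.$$

The function $u$ is strongly additive. Uniformly in the modulus $a$, the reciprocals of the primes $\pi\le x$ with $\pi\equiv1\bmod a$ have sum $y/\varphi(a)+O(1)$; see \cite{P}. This gives
$$\sum_{\pi\le x}\frac{u(\pi)}\pi=y\log y+O(y),\qquad\sum_{\pi\le x}\frac{u(\pi)^2}\pi\ll y\log^2y+y^2\ll y^2.$$
By the Tur\'an--Kubilius inequality, $u(n)\ge(1-\eps/2)\,y\log y$ for all but $o(x)$ integers $n\le x$. Since $\nu(n)\ll\log n$, Proposition \ref{P2} proves (i).

\medskip\noindent
(ii) Fix two primes $p,q\equiv1\bmod2\ell$. Let $\lambda(m)$ be the exponent of $(\Z/m)^\times$, and take $n=pqm$. The subgroup $\langle-1,p,q\rangle$ of $(\Z/n')^\times$ has at most $2\lambda(m)^2$ elements. Moreover $\varphi(m)\le\lambda(m)^2\varphi(n')$, because the unit groups modulo powers of $p$ and of $q$ are cyclic. Thus
\begin{equation}\label{E6}
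r(pqm)\ge\frac{\varphi(m)}{2\lambda(m)^4}-\nu(m)-4.
\end{equation}
Erd\H{o}s, Pomerance and Schmutz \cite[Theorem 1]{EPS} proved that $\lambda(m)\le(\log m)^{c'\log\log\log m}$ for some constant $c'$ and infinitely many $m$. Together with $\varphi(m)\gg m/\log\log m$, this gives (ii).

\medskip\noindent
(iii) Minkowski's bound gives $r(n)\ll\log h_n^+\ll n\log n$, so only the lower bound needs proof. Here, and nowhere else, we use the recent result \cite[Theorem 1.1]{O}. It implies that for each fixed $\delta>0$ there are $\gg_\delta w/\log w$ primes $\pi\le w$ such that $\pi-1$ has no prime factor exceeding $w^\delta$.

Fix $a\ge2$, and take $w=(\log x)^a$ and $\delta=1/(2a)$. With $p$ and $q$ as in (ii), let $v=\lfloor\log(x/pq)/\log w\rfloor$. Let $m$ run through the products of $v$ distinct primes $\pi$ of this kind. Then $pqm\le x$ and
$$\lambda(m)\le w^{\sqrt{\log x}}=x^{o(1)}.$$
For some $c_a>0$, the number $T$ of these $m$ satisfies
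$$T\ge\Bigl(\frac{c_aw}{v\log w}\Bigr)^v=x^{1-1/a+o(1)}.$$
At least half of them are $\ge T/2$, so \eqref{E6} yields $\sum_{n\le x}r(n)\ge x^{2-2/a+o(1)}$. As $a$ is arbitrary, (iii) follows.
\end{proof}

\begin{cor}\label{C2}
For every $B>0$, we have $h_n^+>\exp((\log n)^B)$ for a set of integers $n$ of density $1$. Moreover $\limsup_{n\to\infty}\log\log h_n^+/\log n=1$.
\end{cor}

\begin{proof}
Use $\ell^{r(n)}\le h_n^+$ in parts (i) and (ii) of Theorem \ref{T3}, together with Minkowski's bound.
\end{proof}

A polynomial bound for $h_n^+$ is one of the hypotheses under which Cramer, Ducas and Wesolowski \cite{CDW} find short vectors in cyclotomic ideal lattices. Corollary \ref{C2} shows that such a bound fails for almost all conductors. It gives no information when $n$ is a prime power.

\end{document}
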